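\documentclass{amsart}
\usepackage{amssymb,url}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Hg}{\operatorname{Hg}}
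\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title{Divisible Torsion in Griffiths Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a smooth complex projective variety with a Griffiths group that contains a direct sum of infinitely many copies of $\Q/\Z$, and hence every countable torsion abelian group. In particular, a single variety carries infinitely many classes of order $n$ for all $n\geq2$ at once. Schreieder (for $n=2$) and Alexandrou obtained infinite $n$-torsion on varieties that depend on $n$.
\end{abstract}
\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, the homologically trivial cycles of codimension $j$ modulo algebraic equivalence form a countable group $\Griff^j(X)$. Its rank can be positive \cite{Gri} and even infinite \cite{Cle}. It can also be infinite modulo every prime, by a theorem of Totaro \cite{Tot} that builds on work of Bloch--Esnault \cite{BE}.

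The first torsion classes were found by Schoen \cite{Sch92}. In codimension $2$ the $n$-torsion is finite for every $n$ \cite{MS}. Schreieder \cite{Schr} found fivefolds with infinite $2$-torsion in $\Griff^3$. Alexandrou \cite{Ale} then constructed, for each $n\geq2$, a fivefold whose third Griffiths group has infinitely many elements of order $n$; see \cite{Sca} for smaller ground fields and \cite{AZ} for higher Chow groups. The cycles of \cite{Schr,Ale} are exterior products with a torsion class in the N\'eron--Severi group of a surface, so their order is bounded on any given variety. Exterior products with torsion points of an elliptic curve have unbounded order in the Chow group \cite{Sch00}, but they are algebraically trivial. As far as we know, it has remained open whether the torsion subgroup of a Griffiths group always has finite exponent. We show that it can be as large as countability allows.

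\begin{theorem}\label{thm:main}
There are a smooth complex projective rational variety $X$ and an integer $j$ such that $\Griff^j(X)$ contains $(\Q/\Z)^{\oplus\N}$. In particular, $\Griff^j(X)$ contains $(\Z/n)^{\oplus\N}$ for all $n\geq2$ simultaneously.
\end{theorem}

Every countable torsion abelian group embeds in $(\Q/\Z)^{\oplus\N}$, and we obtain the following.

\begin{corollary}\label{cor:main}
There are integers $a$ and $b$ with the following property. For each $m\geq a+b$ there is a smooth complex projective rational $m$-fold $X$ such that every countable torsion abelian group embeds in $\Griff^j(X)$ for all $a\leq j\leq m-b$.
\end{corollary}

Theorem \ref{thm:main} removes the dependence on $n$ from the infinitude statement of \cite[Theorem 1.1]{Ale}, but it does not contain that theorem. The dimension and the codimension in our example are very large, and our classes are divisible, whereas those of \cite{Ale} are independent modulo $n$. We do not know whether torsion of unbounded order occurs in codimension $3$.

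\subsection{Special curves on Shimura varieties}
In \S\ref{sec:shimura} we attach to an integer $w\geq1$ a compact unitary Shimura variety $S$ of dimension $s$, an ample class $h$, and a variation of Hodge structure $\HH$ of weight zero, which is a $w$-th symmetric power. It occurs in the cohomology of an abelian scheme over $S$ and acquires algebraic classes along special subvarieties $S_v$ of codimension $3$. These are special cycles in the sense of Kudla--Millson \cite{KM}, with coefficients as in \cite{FM}. The use of such fibrewise cycles in Griffiths groups goes back to Schoen \cite{Sch86}.

On a generic four-dimensional linear section of $S$, each $S_v$ becomes a connected curve. A hyperplane meets this curve in $\deg S_v$ points, and the cycles above these points are algebraically equivalent. Their sum is therefore divisible by $\deg S_v$. The main difficulty is to show that these sums are not all algebraically trivial. This rests on the next result.

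\begin{theorem}\label{thm:hodge}
Let $f\colon T\to S$ be a morphism from a smooth projective variety and let $\gamma\in H^{2a}(T,f^*\HH)$ be a Hodge class with $a\leq w-4$. Then for every $\mu\in H^{2s-8}(S,\HH^\vee)$ the class $\gamma\cup f^*\mu$ is divisible by $f^*h^{s-4}$ in $H^*(T,\Q)$.
\end{theorem}

\subsection{Outline of the main arguments}
As in the work of Griffiths \cite{Gri} and Nori \cite{Nor}, we detect cycles by spreading them out over a parameter space. In \S\ref{sec:prelim} we single out cohomology classes on the total space that define $\Q$-valued homomorphisms on cycles modulo algebraic equivalence. Theorem \ref{thm:hodge} provides such a class for the cycles above.

A computation with Hecke operators gives many linear relations among the cohomology classes of the special cycles. We build a singular quasi-projective scheme on which these relations hold modulo algebraic equivalence. On a product of three such schemes they produce infinitely $\ell$-divisible cycles, for every prime $\ell$. Removing a closed subset turns these into divisible torsion, and a product with a quintic threefold gives infinitely many copies.

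It remains to pass to a smooth projective variety. We place our scheme in a fibre of a family with smooth total space, and we multiply its cycles by a cycle in a special fibre of an auxiliary family. To see that the torsion survives, we must bound the denominators of our homomorphisms on the removed subset. This is done by degenerating a conic to a pair of lines in two different ways (Lemma \ref{lem:conic}).

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
All schemes are quasi-projective over an algebraically closed field containing $\C$, and varieties are integral. Homology and cohomology are singular, with rational coefficients unless otherwise stated. We mostly omit Tate twists and pull-backs of cohomology classes. For an abelian group $A$ we put $A_{(\ell)}=A\otimes\Z_{(\ell)}$. The level of a Hodge structure is the largest $|p-q|$ with $H^{p,q}\neq0$.

\subsection{Algebraic cycle groups}\label{sb:cycles}
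Let $A_e(X)$ be the group of $e$-cycles on $X$ modulo algebraic equivalence; see \cite[Chapter 10]{Ful}. It is countable and invariant under extension of the algebraically closed ground field. For $D\subset X$ closed, the sequence
\[
A_e(D)\longrightarrow A_e(X)\longrightarrow A_e(X\setminus D)\longrightarrow0
\]
is exact. We drop the index $e$ when it is clear from the context.

Let $T$ be a smooth variety and let $z$ be a cycle of dimension $e+\dim T$ on a closed subset $\cX\subset X\times T$. The refined Gysin maps give classes $z_t\in A_e(\cX_t)$, compatibly with base change to smooth curves. Hence, if $\Theta\subset T$ is closed and connected, and a closed subset $X'\subset X$ contains $\cX_t$ for all $t\in\Theta$, then the image of $z_t$ in $A_e(X')$ is independent of $t\in\Theta$. Applied to regular models of curves, this also shows that specialization of cycles \cite[\S20.3]{Ful} respects algebraic equivalence.

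\subsection{Vertical classes}
For a complex projective scheme $T$, let $\Hg_j(T)$ be the space of Hodge classes in the lowest weight part of $H_{2j}(T)$. If $T'\to T$ is a surjection of projective schemes, then $\Hg_j(T')\to\Hg_j(T)$ is onto, by \cite[III, \S8.2]{Del} and the semisimplicity of polarizable Hodge structures.

Let $B$ be a smooth complex projective variety and let $[b]\in H^{2\dim B}(B)$ be the class of a point. Let $\cX\to B$ be a projective morphism with geometric generic fibre $X$.

\begin{definition}
A class $\eta\in H^{2e+2\dim B}(\cX)$ is \emph{$i$-vertical} if for every projective $B$-scheme $T$, every $j\geq\dim T-i$ and every $\xi\in\Hg_{e+j}(\cX_T)$ we have
\[
\pr_{T*}(\eta\cap\xi)\in[b]\cap\Hg_j(T).
\]
\end{definition}

By resolution of singularities it suffices to test this on smooth connected $T$. The property is preserved by pull-back along $B$-morphisms, and it can be checked on the irreducible components of $\cX$.

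An $e$-cycle $z$ on $X$ is defined over the function field of a projective variety $T$ that is generically finite over $B$. Let $\bar z$ be its closure in $\cX_T$ and put
\[
\lambda_\eta(z)=\frac{\deg(\eta\cap[\bar z])}{\deg(T/B)}.
\]
By the projection formula this is independent of $T$.

\begin{lemma}\label{lem:functional}
If $\eta$ is $0$-vertical, then $\lambda_\eta$ induces a homomorphism $A_e(X)\to\Q$.
\end{lemma}

\begin{proof}
Taking $j=\dim B>\dim T$ in the definition, we see that $\eta$ vanishes on cycles of dimension $e+\dim B$ that do not dominate $B$. Now let $(z_t)$ be a family of $e$-cycles on $X$ parametrized by a smooth projective curve, and let $t_0,t_1$ be two points of this curve. Spread the curve out to a smooth projective variety $T$ of dimension $\dim B+1$, the points to divisors $D_0,D_1\subset T$, and the family to a cycle $\xi$ on $\cX_T$. By assumption $\pr_{T*}(\eta\cap\xi)=c\,[b]\cap[T]$ for some $c\in\Q$. Intersecting with $D_0$ and $D_1$ gives $\lambda_\eta(z_{t_0})=c=\lambda_\eta(z_{t_1})$.
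\end{proof}

On cycles supported in a closed subset $\cX'\subset\cX$, the map $\lambda_\eta$ depends only on $\eta|_{\cX'}$. If this restriction vanishes, then $\lambda_\eta$ descends to the geometric generic fibre of $\cX\setminus\cX'$.

\begin{lemma}\label{lem:permanence}
\leavevmode
\begin{enumerate}
\item Let $\iota\colon\cX\to\cX'$ be a closed embedding over $B$ of smooth projective varieties. If $\eta$ is $i$-vertical, then so is $\iota_*\eta$.
\item Let $\eta_1$ be $i$-vertical on $\cX_1\to B_1$, whose fibres have dimension at most $d$, and let $\eta_2$ be $(i+d)$-vertical on $\cX_2\to B_2$. Then $\eta_1\times\eta_2$ is $i$-vertical over $B_1\times B_2$, and $\lambda_{\eta_1\times\eta_2}(z_1\times z_2)=\lambda_{\eta_1}(z_1)\lambda_{\eta_2}(z_2)$.
\item Suppose in (2) that $\cX_2=M\times B_2$ and $\eta_2=\alpha\times[b_2]$, where $M$ is smooth projective and $\alpha$ is a cycle with rational coefficients. Then $\lambda_{\eta_1\times\eta_2}(z)=\lambda_{\eta_1}(\pr_{1*}(\alpha\cdot z))$.
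\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $\xi=g_*(\gamma\cap[T'])$, where $T'$ is smooth projective, $g\colon T'\to\cX'_T$, and $\gamma$ is a Hodge class. The refined pull-back $\iota^![T']$ is algebraic. Hence $\xi'=g_*(\gamma\cap\iota^![T'])$ is a Hodge class on $\cX_T$, and $\iota_*\eta\cap\xi=\iota_*(\eta\cap\xi')$ by \cite[\S19.2]{Ful}.

(2) Given $T\to B_1\times B_2$, apply the definition for $\eta_2$ to the $B_2$-scheme $\cX_1\times_{B_1}T$, which has dimension at most $\dim T+d$. Then apply the definition for $\eta_1$ to $T$. The formula follows by taking the product of closures of $z_1$ and $z_2$.

(3) By \S\ref{sb:cycles} we may assume that $z$ is defined over $\overline{\C(B_1)}$, and then this is the projection formula.
\end{proof}

The next lemma is a form of Griffiths' argument \cite{Gri}.

\begin{lemma}\label{lem:curve}
Assume that $B$ is a curve and that $\cX$ is smooth of dimension $2e+2$. Assume that for very general $b$ the Hodge structure $H^{2e+1}(\cX_b)$ is simple of level greater than $2i+1$. Then every Hodge class $\eta\in H^{2e+2}(\cX)$ that vanishes on all fibres is $i$-vertical.
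\end{lemma}

\begin{proof}
Let $T$ be smooth and connected, and put $\delta=\dim T-j\leq i$. If $T\to B$ is constant, then $\eta$ vanishes on $\cX_T$. Otherwise choose a dense affine open $U\subset B$ over which $T$ and $\cX$ are smooth. By assumption $\eta$ lifts to $\eta_U\in H^{2e+2}_c(\cX_U)$. Consider $\beta=\pr_{T*}(\eta_U\cup\xi)$ in the middle term of the Leray sequence of $T_U\to U$:
\[
0\longrightarrow H^2_c(U,R^{2\delta})\longrightarrow H^{2\delta+2}_c(T_U)\longrightarrow H^1_c(U,R^{2\delta+1})\longrightarrow0.
\]
The image of $\beta$ on the right is obtained from $\eta_U$ through the morphism of local systems $\xi_*\colon H^{2e+1}(\cX_b)\to H^{2\delta+1}(T_b)$. This is a morphism of Hodge structures whose target has level at most $2i+1$, so it is zero.

Thus $\beta$ is the Gysin image of a class on $T_b$. By semisimplicity of monodromy this class can be chosen invariant, and then it extends to $T$ \cite[II, \S4]{Del}. So the image of $\beta$ in $H^*(T)$ is $[b]\cup\beta'$ for some $\beta'$. As this image is a Hodge class, $\beta'$ can be chosen to be one.
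\end{proof}

\section{Two families over curves}

\subsection{Quintic threefolds}
We need infinitely many cycles that are not divisible. For Chow groups such statements are proved in \cite{BE,Tot}; see also \cite[Appendix A]{CTS}. Here we need a version for the maps $\lambda_\eta$.

\begin{proposition}\label{prop:quintic}
There are a complex curve $B_0$, a smooth projective threefold $Z$ over $k_0=\overline{\C(B_0)}$, and a set $I$ of $0$-vertical classes with the following properties. Each $\eta\in I$ lies on a smooth projective model of $Z$ over a finite cover of $B_0$, and the image $\Lambda$ of
\[
\lambda_Z=(\lambda_\eta)_{\eta\in I}\colon A_1(Z)\longrightarrow\Q^I
\]
is free of infinite rank.
\end{proposition}

\begin{proof}
Let $B_0\subset|\cO_{\PP^4}(5)|$ be a very general complete intersection curve of quadrics through the point $0=[x_0x_1x_2x_3x_4]$. Let $\mathcal Z\to B_0$ be the family of quintics and $Z$ its geometric generic fibre. By the Lefschetz theorem for fundamental groups, this family has the same monodromy group as the universal one. By Picard--Lefschetz theory, all its subgroups of finite index act irreducibly on $H^3$. In particular $H^3(\mathcal Z_b)$ is simple of level $3$ for very general $b$.

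Let $I$ consist of all Hodge classes of degree $4$ that vanish on all fibres, on all smooth projective models of $Z$ over finite covers of $B_0$ with function field in $k_0$. They are $0$-vertical by Lemma \ref{lem:curve}. Call a $1$-cycle $z$ \emph{negligible} if $[\bar z]=0$ in $H^4(\mathcal Z_U)$ for a dense open subset $U$ of some finite cover. By duality, a Hodge class on a model is orthogonal to the classes of $I$ on that model exactly when it is supported on fibres. Passing to common covers, we see that $\ker\lambda_Z$ consists of the negligible cycles. For $z$ of degree zero, let $\AJ(z)$ be its normal function.

\begin{claim}\label{cl:torus}
There is an integer $C>0$ such that $C\AJ(z)=0$ for all negligible $z$.
\end{claim}

Put $\mathcal U=\mathcal Z_U\setminus|\bar z|$. By strictness, there is a class $\beta\in W_4H^3(\mathcal U)$ with residue $\bar z$. For general $b$, the image of $H^3(\mathcal U)\to H^3(\mathcal U_b)$ meets $H^3(\mathcal Z_b)$ trivially, because the latter has no monodromy invariants. Hence $\beta_b$ has type $(2,2)$. If $\gamma_b\in H^3(\mathcal U_b,\Z)$ has residue $z_b$, then $\gamma_b-\beta_b\in H^3(\mathcal Z_b,\Q)$ represents $\pm\AJ(z_b)$, see \cite{Car}. So $\AJ(z)$ is a multivalued flat section of $H^3(\mathcal Z_b,\Q/\Z)$.

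Let $t$ be a local parameter of $B_0$ at $0$. At the point $(1:0:0:0:0)$ of $\mathcal Z_0$, the total space has algebraic local coordinates with $t=y_1y_2y_3y_4$. The small tori $\{|y_i|=\varepsilon_i\}\cap\mathcal Z_t$, with $\prod\varepsilon_i=|t|$, all have the same class $\theta\in H_3(\mathcal Z_t,\Z)$. It is not torsion, since the holomorphic $3$-form is a unit times $d\log y_1\wedge d\log y_2\wedge d\log y_3$.

Take any point of the cover above $0$, with ramification index $e$. Substitute $y_i=u_i^e$; on an \'etale neighbourhood of the origin, this lifts to the cover. The complement of $\mathcal U$ pulls back into the zero set of a nonzero function. In a chart of a toric resolution adapted to its Newton polyhedron, this function becomes a monomial times a unit near the origin. We obtain a smooth variety $V$, a normal crossing divisor $D\subset V$ with a quadruple point, and a morphism $V\setminus D\to\mathcal U$. It maps a small $4$-torus around that point, as a finite covering, onto a torus $\{|y_i|=\varepsilon_i\}\subset\mathcal U$. The pull-back of $\beta$ lies in $W_4H^3$, so it has no triple residues and vanishes on the $4$-torus. Therefore $\theta$ is represented by an integral cycle in $\mathcal U_b$ on which $\beta_b$ vanishes, and $\langle\AJ(z_b),\theta\rangle=0$ in $\Q/\Z$.

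This holds for every branch of $\AJ(z)$ near $0$. Each branch is thus orthogonal to the whole monodromy orbit of $\theta$. By irreducibility this orbit spans a subgroup of finite index, which proves the claim.

By the claim, $\lambda_Z(\Griff^2(Z))$ surjects onto the Abel--Jacobi image modulo torsion, which has infinite rank by Clemens \cite{Cle}. Let $z_1,\dots,z_m$ be cycles of degree zero defined over a cover $B'$, and let $B''\subset B'$ be the locus of smooth quintics. Suppose that $z$ has degree zero and that $\lambda_Z(z)\in\sum\Q\lambda_Z(z_i)$. Then $\sigma z-z$ is negligible for every automorphism $\sigma$ of $k_0/\C(B')$, so $C\AJ(z)$ is a single-valued normal function on $B''$. Its class lies in the finitely generated group $H^1(B'',R^3\Z)$, and it vanishes only if $z$ is negligible \cite[\S8.2.2]{Voi}. As $A_1(Z)/\Griff^2(Z)$ is cyclic, every subgroup of finite rank of $\Lambda$ is finitely generated. By Pontryagin's criterion, the countable group $\Lambda$ is free.
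\end{proof}

\subsection{Pencils through a Fermat hypersurface}

\begin{proposition}\label{prop:pencil}
For every $i\geq0$ there are a smooth projective variety $\mathcal N$ over $B=\PP^1$, an $i$-vertical class $\eta$ on $\mathcal N$, and a morphism $x$ from the geometric generic fibre to $\PP^1$, such that:
\begin{enumerate}
\item $x$ is smooth along $x^{-1}(0)$, and the closure of this fibre in $\mathcal N$ is $M\times B$ for a smooth complex projective variety $M$;
\item $\eta|_{M\times B}=-\nu\times[b]$ for a middle-dimensional cycle $\nu$ on $M$ with $\nu^2\neq0$;
\item $\eta$ vanishes on the closures of $x^{-1}(-1)$ and $x^{-1}(\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $e=i+2$. Let $M=\{F_0=0\}\subset\PP^{2e+1}$ be the Fermat hypersurface of degree $2e+2$, with hyperplane class $H$, and let $P\subset M$ be an $e$-plane. The class $\nu=(2e+2)[P]-H^e$ is primitive. It is nonzero because $[P]^2$ is an integer, so $\nu^2\neq0$ by the Hodge--Riemann relations.

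Let $F_1,F_2$ be forms of degree $2e+2$ that cut out a Lefschetz pencil $(M_b)$ on $M$. Consider the smooth variety $\{t_0F_0+t_1F_1+t_2F_2=0\}\subset\PP^2\times\PP^{2e+1}$, and let $\mathcal N$ be its pull-back to the blow-up of $\PP^2$ at $o=(1:0:0)$. Let $B$ be the pencil of lines through $o$ and put $x=t_1/t_0$. The exceptional divisor is $M\times B$, and we set $\eta=[\nu\times B]$. Then (1) and (2) are clear, and (3) holds because the lines $t_0+t_1=0$ and $t_0=0$ miss $o$.

The fibre $\mathcal N_b\subset\PP^1\times\PP^{2e+1}$ is the blow-up of $\PP^{2e+1}$ along $M_b$. For very general $b$, the Hodge structure $H^{2e+1}(\mathcal N_b)=H^{2e-1}(M_b)$ is simple by Picard--Lefschetz theory, and it has level $2e-1>2i+1$. The vanishing cycles are nonzero, so $H^{2e}(M_b)=\Q$ for all $b$. Hence $H^{2e+2}(\mathcal N_b)$ has dimension $2$ for all $b$, and its elements are detected by their intersection numbers with the two classes of degree $2e$ from $\PP^1\times\PP^{2e+1}$. These numbers vanish for $\eta$, as $\nu$ is primitive. Now apply Lemma \ref{lem:curve}.
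\end{proof}

\subsection{Degenerating a conic}

\begin{lemma}\label{lem:conic}
Let $(x,y)\colon Y\to\A^2$ be a morphism of schemes over $k$, with fibre $Y_0$ over the origin. Let $\lambda$ be a homomorphism on $A_e(Y)$ that vanishes on cycles supported in $\{x=-1\}$ or in $\{y=-1\}$. Let $\alpha,\beta$ be algebraically independent over $k$, and let $Y_{\mathcal C}$ be the preimage of the conic
\[
\mathcal C=\{xy+\beta x+\alpha y=0\}
\]
over $\overline{k(\alpha,\beta)}$. Then $\lambda(A_e(Y_{\mathcal C}))\subset\lambda(A_e(Y_0))$.
\end{lemma}

\begin{proof}
Let $z$ be a cycle on $Y_{\mathcal C}$. Let $T'$ be the normalization of the $(\alpha,\beta)$-plane in a finite extension over which $z$ is defined, and let $T\to T'$ be a resolution. Spreading out $z$ gives classes $z_t\in A_e(Y_{\mathcal C_t})$ with $\lambda(z_t)=\lambda(z)$ for all $t\in T$. Fix a point of $T'$ above the origin. Its fibre $\Theta\subset T$ is connected, so for $t\in\Theta$ the class $z_t$ is a fixed class $z_\Theta\in A_e(Y_{\{xy=0\}})$.

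As $T'$ is finite over the plane, there is a smooth connected curve $T_1\to T$ that meets $\Theta$ and is finite over the axis $\beta=0$. Over $T_1$ the conic is $y(x+\alpha)=0$. Hence $z_t=z'_t+z''_t$ for two families of cycles over $T_1$, supported in $\{y=0\}$ and in $\{x=-\alpha\}$. The value $\lambda(z''_t)$ is constant and vanishes when $\alpha=1$. Thus $z_\Theta=z_1'+z_1''$, with $z'_1$ supported in $\{y=0\}$, with $z_1''$ supported in $\{x=0\}$, and with $\lambda(z_1'')=0$. In the same way the axis $\alpha=0$ gives $z_\Theta=z_2'+z_2''$, with the same supports and with $\lambda(z_2')=0$.

The class $z_1'-z_2'\in A_e(Y_{\{y=0\}})$ vanishes on the open subset $x\neq0$, so it comes from $Y_0$. Finally $\lambda(z)=\lambda(z_1')=\lambda(z_1'-z_2')$.
\end{proof}

\section{Special cycles on a unitary Shimura variety}\label{sec:shimura}

Let $E=\Q(\mu_{12})\subset\C$, with ring of integers $\cO$ and real subfield $E^+=\Q(\sqrt3)$. The ring $\cO$ is principal and $E/E^+$ is unramified at all finite primes. The element $\pi_0=1-2\sqrt3$ generates one of the two primes of $E^+$ above $11$. We have $\cO/\pi_0=\mathbb F_{121}$, and $\mu_{12}$ maps isomorphically onto the elements of norm one in this field.

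Fix $w\geq1$ and put $q=15w$ and $n=q+3$. Endow $V=E^n\supset L=\cO^n$ with the hermitian form
\[
\langle x,y\rangle=\sum_{i\leq q}x_i\bar y_i+\pi_0\sum_{i>q}x_i\bar y_i,
\]
and let $v_0$ be the first basis vector. The form has signature $(q,3)$ on $V\otimes_E\C$ and is definite at the other infinite place. The group $\Gamma=\{g\in U(L): g\equiv1\bmod\pi_0\}$ is a torsion-free cocompact lattice in $SU(q,3)$. Let $\DD$ be the domain of positive definite $q$-planes $P\subset V\otimes_E\C$. Then $S=\Gamma\backslash\DD$ is a smooth projective variety of dimension $s=3q$. Let $h$ be a very ample multiple of its canonical class, and put $c=s-4$.

The space $V$ defines a rational variation of Hodge structure $\mathbb V$ of weight zero with an action of $E$. In $V\otimes_E\C$, the plane $P$ has type $(0,0)$ and $P^\perp$ has type $(-1,1)$. The components at the other infinite place have type $(0,0)$. Let $\mathcal P$ be the tautological subbundle of rank $q$ and $\mathcal Q$ the quotient bundle of rank $3$, so that $\Omega^1_S=\mathcal P\otimes\mathcal Q^\vee$. We put
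\[
\HH=\Sym^w_E\mathbb V\qquad\text{and}\qquad\cH=\HH\otimes_E\C,
\]
and we also write $\cH$ for the associated flat bundle.

For $v\in V$ with $\langle v,v\rangle>0$, let $\DD_v=\{P: v\in P\}$ and $S_v=\Gamma_v\backslash\DD_v$, where $\Gamma_v$ is the stabilizer of $v$. The map $S_v\to S$ is a finite immersion of codimension $3$. Let $d_v=\int_{S_v}h^{s-3}$, and let $\zeta_v\in H^6(S,\HH)$ be the Gysin image of $v^w\in H^0(S_v,\HH)$.

\subsection{Relations among the special cycles}
The recursion in the following proof is a form of Eichler's commutation relation for theta series.

\begin{proposition}\label{prop:hecke}
For every prime $\ell$ there is an integer $C$ such that, for all $r\geq0$, the class $\ell^{3r+C}\zeta_{v_0}$ lies in the $\cO_{(\ell)}$-span of the classes $\zeta_v$ with $v\in L$ and $\ell^{5r}\mid d_v$.
\end{proposition}

\begin{proof}
Choose a prime $\mathfrak l\neq(\pi_0)$ of $E^+$ above $\ell$, with uniformizer $\varpi$ and residue field of order $Q$. Put $R=Q^{n-1}$. The lattice $L_{\mathfrak l}$ is self-dual. Let $K=U(L_{\mathfrak l})$, and let $\Delta$ be the group of unitary automorphisms of $L[1/\mathfrak l]$ that are congruent to $1$ modulo $\pi_0$. Then $\Delta\cap K=\Gamma$. If $\mathfrak l=(\pi\bar\pi)$ splits in $E$, let $u$ be the product of $\pi/\bar\pi$ with the root of unity for which $u\equiv1\bmod\pi_0$. The scalar $u$ and the matrix $\operatorname{diag}(1,u,1,\dots,1)$ lie in $\Delta$.

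Strong approximation for $SU(V)$ and a comparison of determinants give $U(V_{\mathfrak l})=K\Delta$. The same argument applies to the stabilizers of any $v\in\Delta v_0$: the lattice $L_{\mathfrak l}\cap v^\perp$ contains a vector of unit norm, so the stabilizer in $K$ has the same determinants as $K$. It follows that
\[
\Gamma\backslash\Delta v_0\xrightarrow{\ \sim\ }K\backslash\mathcal S,\qquad\text{where }\mathcal S=\{v\in V_{\mathfrak l}:\langle v,v\rangle=1\}.
\]

To a locally constant function $\varphi\colon\mathcal S\to\Q$ with compact support we attach the cycle $\sum_{v\in\Delta v_0}\varphi(v)[\DD_v]\otimes v^w$. It has a class $\zeta(\varphi)$ in the direct limit of the groups $H^6(\Gamma'\backslash\DD,\HH)$ over the subgroups $\Gamma'\subset\Gamma$ of finite index, and $\zeta$ is $\Delta$-equivariant. Omitting $v^w$ and dividing the degree by $[\Gamma:\Gamma']$, we get a $\Delta$-invariant number $d(\varphi)$. If $\varphi$ is the indicator function of $Kv$ with $v\in\Delta v_0$, then $\zeta(\varphi)=\zeta_v$ and $d(\varphi)=d_v$.

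The commutative Hecke algebra of $K$ thus acts compatibly on $K$-invariant functions and on $H^6(S,\HH)$. The group $\Delta$ preserves the normalized $L^2$-product of harmonic forms. Hence the Hecke operators on $H^6(S,\cH)$ are normal, and in particular diagonalizable. We now choose one such operator $\mathsf T$, and denote its degree by $D$.

\emph{Inert case.} By Witt's theorem the $K$-orbits in $\mathcal S$ are indexed by the integer $m\geq0$ for which $\varpi^mv$ is primitive. Let $\one_m$ be their indicator functions. Let $\mathsf T$ be the sum over the Kneser neighbours
\[
\{x\in L_{\mathfrak l}:\varpi\mid\langle x,e\rangle\}+\cO_{\mathfrak l}\,\varpi^{-1}e,\qquad e\text{ primitive},\quad\varpi^2\mid\langle e,e\rangle .
\]
There are $Q$ of them for each isotropic line $\bar e$ modulo $\varpi$. Passing to a neighbour raises $m$ by one exactly when $\bar e$ is not orthogonal to $\varpi^mv$ modulo $\varpi$. This happens for $R^2$ neighbours if $m>0$, and for $R^2+\epsilon R$ neighbours if $m=0$, where $\epsilon=(-1)^n$. If $m>0$, exactly one neighbour lowers $m$ by one. The others leave $m$ unchanged. With $R'=R^2$ and $\mathsf t=\mathsf T-D+R'+1$ we get
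\begin{gather*}
\mathsf t\one_0=(1-\epsilon R)\one_0+\one_1,\qquad
\mathsf t\one_1=(R^2+\epsilon R)\one_0+\one_2,\\
\mathsf t\one_m=R^2\one_{m-1}+\one_{m+1}\quad(m\geq2).
\end{gather*}
Put $z_m=\zeta(\one_m)$, $\chi=1$ and $\chi'=-\epsilon R$.

\emph{Split case.} Here $U(V_{\mathfrak l})=GL_n(E^+_{\mathfrak l})$, and $\mathcal S$ consists of the pairs $(x,\xi)$ of a vector and a linear form with $\xi(x)=1$. We take $x$ to be the component at $\pi$. Let $\one_{i,m}$ be the indicator function of the orbit on which $x$ has valuation $i$ and $\xi$ has valuation $-i-m$. Let $\mathsf T$ be the sum over the sublattices of index $Q$, which correspond to hyperplanes $H$ modulo $\varpi$. Write $\bar x,\bar\xi$ for the reductions of primitive multiples of $x,\xi$. On passing to the sublattice, the valuation of $x$ drops by one exactly when $\bar x\notin H$, and that of $\xi$ rises by one exactly when $H=\ker\bar\xi$. With $R'=R$ and $\mathsf t=\mathsf T-D+R'+1$ we get
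\begin{gather*}
\mathsf t\one_{i,0}=\one_{i,0}+\one_{i+1,0}+\one_{i,1},\qquad
\mathsf t\one_{i,1}=(R-1)\one_{i+1,0}+\one_{i,2},\\
\mathsf t\one_{i,m}=R\one_{i+1,m-1}+\one_{i,m+1}\quad(m\geq2).
\end{gather*}
Put $z_m=\zeta(\one_{0,m})$ and $\chi=\chi'=u^w$. Then $\zeta(\one_{i,m})=\chi^iz_m$.

In both cases $z_0=\zeta_{v_0}$ and
\begin{equation}\label{eq:series}
(1-\mathsf tX+\chi R'X^2)\sum_{m\geq0}z_mX^m=(1-X)(1-\chi'X)\,z_0 .
\end{equation}
In particular $z_m=p_m(\mathsf t)z_0$ for polynomials $p_m$ over $E$. The degrees satisfy the same identity with $u$ replaced by $1$ and $\mathsf t$ by $R'+1$. Hence for $m\geq1$ the degree attached to $z_m$ is divisible by $(R')^{m-1}$.

\begin{claim}\label{cl:roots}
Let $t$ be an eigenvalue of $\mathsf t$ on $\C[\mathsf t]z_0\subset H^6(S,\cH)$. Then neither $1$ nor $\chi$ is a root of $X^2-tX+\chi R'$.
\end{claim}

In the split case the adjoint of $\mathsf T$ is the sum over superlattices. Exchanging $x$ and $\xi$ gives $\mathsf t^*\one_{0,0}=\one_{0,0}+\one_{-1,0}+\one_{-1,1}$, so $\mathsf t^*z_0=\chi^{-1}\mathsf tz_0$ and $\bar t=\chi^{-1}t$. As $|\chi|=1$ and $\chi\neq1$, this excludes $t=1+\chi R$ and $t=\chi+R$.

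In the inert case we must exclude the eigenvalue $D$ of $\mathsf T$. The operator $\mathsf T$ is a sum of $D$ elements of $\Delta\subset SU(q,3)$, acting unitarily. A harmonic eigenform with eigenvalue $D$ is therefore fixed by each of them. Together with $\Gamma$ they generate a group in which $\Gamma$ has infinite index, because successive neighbours make $m$ arbitrarily large. By the Borel density theorem this group is dense in $SU(q,3)$. The form is then invariant under the centre $\mu_n$, which acts trivially on $\DD$ and by $w$-th powers on $\cH$. As $0<w<n$, the form is zero. This proves the claim.

From now on $C$ denotes constants independent of $m$ and $r$. Let $\val$ be a valuation of $\overline\Q$ with $\val(\ell)=1$, and put $\rho=\val(R')\geq15w$. Let $\alpha,\beta$ be the roots in Claim \ref{cl:roots}. Since $\val(\chi)\leq w$, we may assume $\val(\alpha)\leq(\rho+w)/2$. For $m\geq1$, identity \eqref{eq:series} gives
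\[
p_{m+1}(t)-\beta p_m(t)=(\alpha-1)(\alpha-\chi')\alpha^{m-1}.
\]
By the claim the right side vanishes only in the inert case with $\alpha=\beta=\chi'$, and then $p_m(t)=(\alpha-1)\alpha^{m-1}$. In all cases
\begin{equation}\label{eq:slope}
\min\{\val p_m(t),\val p_{m+1}(t)\}\leq m(\rho+w)/2+C .
\end{equation}

The algebra $E[\mathsf t]/\operatorname{Ann}(z_0)$ is a product of number fields. Let $\widetilde\cO$ be the integral closure of $\cO_{(\ell)}$ in it. Since \eqref{eq:slope} holds for all $t$ and all $\val$, the fractional ideal of $\widetilde\cO$ generated by $p_m$ and $p_{m+1}$ contains $\ell^{\lceil m(\rho+w)/2\rceil+C}$. Moreover $\ell^C\widetilde\cO$ lies in the $\cO_{(\ell)}$-span of finitely many powers of $\mathsf t$. Using the recursion once more, we find that
\[
\ell^{\lceil m(\rho+w)/2\rceil+C}z_0\in\sum_{|m'-m|\leq C}\cO_{(\ell)}\,z_{m'} .
\]
Finally, $\ell^{m'w}z_{m'}=\zeta_v$ for a vector $v\in L$ with $\val(d_v)\geq\rho(m'-1)$. We have $(\rho+w)/2+w\leq3\rho/5$. The proposition follows by taking the least $m$ with $\rho(m-C-1)\geq5r$.
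\end{proof}

\subsection{Cycles on an abelian scheme}\label{sb:abelian}
We realize the classes $\zeta_v$ by homomorphisms of abelian varieties, as in \cite{KR}. Let $A_0$ be an abelian surface with $H_1(A_0,\Z)=\cO$ such that $H_1(A_0)\otimes_E\C$ has type $(0,-1)$. Then $L\otimes_{\cO}H_1(A_0,\Z)$ is the first homology of an abelian scheme $A\to S$. Let $Y\to S$ be the $w$-th fibre power of $A_0\times A^\vee$, and let $g$ be its relative dimension. The eigenspaces of multiplication by $2$ give a decomposition $H^*(Y)=\bigoplus H^i(S,R^j)$, where $R^j$ is the cohomology of the fibres. It is compatible with products and base change. Let $\theta\in H^0(S,R^2)$ be the class of a product polarization.

We have $\mathbb V\subset H^1(A_0)\otimes H^1(A^\vee)$, so $\mathbb V^{\otimes w}$ lies in the primitive part of $R^{2w}$. Let $\varepsilon\in E^{\otimes w}$ be the idempotent attached to the multiplication map $E^{\otimes w}\to E$. We embed $\HH$ in $\mathbb V^{\otimes w}$ by $\beta v^w\mapsto\beta\varepsilon v^{\otimes w}$. By the Hodge--Riemann relations, $\theta^{g-2w}\HH\subset R^{2g-2w}$ is dual to $\HH$.

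Over $S_v$, a vector $v\in L$ defines a homomorphism $A_0\to A$. The pull-back of the Poincar\'e bundle is a divisor on $A_0\times A^\vee$ with class $v$. Fix $c_0>0$ with $c_0\varepsilon\in\cO^{\otimes w}$. For $\beta\in\cO$, an integral combination of products of such divisors gives a cycle $y(\beta,v)$ of codimension $w$ on $Y\times_SS_v$ with class $c_0\beta v^w$. Its push-forward to $Y$ has class $c_0\beta\zeta_v$. In particular the class
\[
\mu=\zeta_{v_0}\,\theta^{g-2w}\,h^{c-3}\in H^{2c}(S,\HH^\vee)\subset H^{2c+2g-2w}(Y)
\]
is algebraic.

\begin{lemma}\label{lem:nonzero}
We have $\int_Y\mu\,h\,\zeta_{v_0}\neq0$.
\end{lemma}

\begin{proof}
Suppose that some $P\in\DD$ contains $v_0$ and $\gamma v_0$, with $\gamma\in\Gamma$. By the Cauchy--Schwarz inequality at both infinite places, all conjugates of $\langle\gamma v_0,v_0\rangle\in1+\pi_0\cO$ have absolute value at most $1$. So this number is a root of unity, hence equal to $1$, and $\gamma v_0=v_0$. Thus $S_{v_0}\to S$ is an embedding, with normal bundle $\mathcal Q$.

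The integral is therefore the product of $\int_{S_{v_0}}c_3(\mathcal Q)h^{c-2}$ with the number $(v_0^w)^2\theta^{g-2w}$, computed on a fibre. The second factor is nonzero by the Hodge--Riemann relations. The first is nonzero by Hirzebruch proportionality, since $c_3(\mathcal Q)$ is a nonzero effective class on the Grassmannian that is dual to $\DD_{v_0}$.
\end{proof}

\section{Hodge classes with coefficients}

The proof of Theorem \ref{thm:hodge} uses two lemmas. Cotangent vectors of $S$ lie in $\mathcal P\otimes\mathcal Q^\vee$, so we may speak of their rank.

\begin{lemma}\label{lem:rankone}
Let $\Sigma\subsetneq S$ be a subvariety whose conormal vectors at smooth points all have rank at most one. Then either $\codim\Sigma=q$, or $\codim\Sigma=3$ and the normalization of $\Sigma$ is a smooth compact quotient of the domain of $SU(q-1,3)$.
\end{lemma}

\begin{proof}
Realize $\DD$ as a bounded domain of $3\times q$ matrices $X$. The conormal bundle of the preimage $\widetilde\Sigma$ of $\Sigma$ is Lagrangian, and each $2\times2$ minor $m(\xi)$ vanishes on it. It is therefore locally invariant under the Hamiltonian flows $(X,\xi)\mapsto(X+t\nabla m(\xi),\xi)$. For $\xi\neq0$, some gradient $\nabla m(\xi)$ is nonzero. Hence every smooth point of $\widetilde\Sigma$ lies on a line whose intersection with $\DD$ is contained in $\widetilde\Sigma$.

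By the Ax--Lindemann theorem \cite{UY}, \cite[Theorem 1.6]{KUY}, the Zariski closure of the image of such a line is weakly special. That is, it is the image of $\DD_1\times\{x_2\}$, where $\DD'=\DD_1\times\DD_2\subset\DD$ is a totally geodesic subdomain that uniformizes a special subvariety $S'$, see \cite[\S4]{Moo}. There are only countably many special subvarieties. Starting from a very general point of $\Sigma$, we thus have $\Sigma\subset S'$. So at some point the conormal space of $\DD'$ is a linear space of matrices of rank at most one.

Move this point to the origin. After unitary changes of bases, the tangent space of $\DD'$ is defined by the vanishing of some entries of the first row, or of some entries of the first column. Since $\DD'$ is totally geodesic, this space is stable under $X\mapsto XX^*X$. Suppose that $X_{11}$ is required to vanish but $X_{i1}$ and $X_{1j}$ are not. Then the matrix with ones in positions $(i,1),(i,j),(1,j)$ and zeros elsewhere violates stability. So the equations consist of no entries, a whole column, or a whole row. Accordingly $\DD'$ is the domain of $SU(q,3)$, $SU(q-1,3)$ or $SU(q,2)$. These domains are irreducible, so $\DD_2$ is a point and $\Sigma=S'$.
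\end{proof}

\begin{lemma}\label{lem:VZ}
Let $S'$ be the quotient of the domain of $SU(q',3)$ by a torsion-free cocompact lattice, where $q'\geq6$. Let $\LL$ be a semisimple complex local system on $S'$. Then cup product with an ample class gives isomorphisms $H^0(S',\LL)\to H^2(S',\LL)$ and $H^3(S',\LL)\to H^5(S',\LL)$.
\end{lemma}

\begin{proof}
We may pass to a finite \'etale Galois cover. The maps are injective by hard Lefschetz \cite{Sim}, so it suffices to compare dimensions. By Margulis superrigidity \cite{Mar}, we may assume that $\LL$ is the tensor product of a unitary local system with a finite-dimensional representation of $SU(q',3)$. By Matsushima's formula \cite[Chapter VII]{BW}, $H^*(S',\LL)$ is then a sum of relative Lie algebra cohomology groups of irreducible unitary representations.

By Vogan--Zuckerman \cite{VZ}, each nonzero summand is the cohomology of a product of Grassmannians $\prod\operatorname{Gr}(p_i,p_i+q_i)$, shifted up by $\sum q_i(3-p_i)$, where $\sum p_i=3$ and $\sum q_i=q'$. If no $p_i$ equals $3$, the shift is at least $q'\geq6$. So a summand that is nonzero in some degree at most $5$ comes from a single Grassmannian of positive dimension, with shift $0$ or $3$. For each of these, the dimensions in degrees $0$ and $2$ agree, and so do those in degrees $3$ and $5$.
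\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
The pairing $\HH\otimes\HH^\vee\to\Q$ is the trace of an $E$-bilinear pairing. It suffices to treat the $E$-valued cup product, and we may do so after applying $\otimes_E\C$. Thus $\gamma\in F^aH^{2a}(T,f^*\cH)$. Note that $F^1\cH=0$ and $\operatorname{gr}_F^{-t}\cH=\Sym^{w-t}\mathcal P\otimes\Sym^t\mathcal Q$.

By Saito's decomposition theorem \cite{Sai}, the filtered direct image of $\cO_T$ is the sum of its shifted cohomology modules. These are semisimple regular holonomic $\mathcal D_S$-modules and satisfy hard Lefschetz. We place de Rham complexes in degrees $0,\dots,s$ and number the modules $\cM_k$ so that
\begin{equation}\label{eq:decomposition}
H^{2a}(T,f^*\cH)=\bigoplus_kH^{2a-k}(S,\Omega^\bullet_S\otimes\cH\otimes\cM_k).
\end{equation}
This is compatible with the Hodge filtrations, where $F^a$ of the complex on the right has terms $\Omega^j_S\otimes F^{a-j}(\cH\otimes\cM_k)$. We have $F^{k+1}\cM_k=0$. Indeed, $\omega_S\otimes F^b\cM_k$ is the image of $R^{k+s}f_*$ of the complex with terms $\Omega^j_T\otimes f^*\mathcal D_{S,\leq j-s-b}$, and this complex begins in degree $s+b$.

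Split each $\cM_k$ into simple modules. Cup products with $\mu$ and $h$ respect the resulting decomposition, so we may treat one nonzero component
\[
\gamma_{\cM}\in H^m(S,\Omega^\bullet_S\otimes\cH\otimes\cM),\qquad m=2a-k\geq0,
\]
at a time. Write $H^j(\cM)=H^j(S,\Omega^\bullet_S\otimes\cM)$. It suffices to show that
\begin{equation}\label{eq:surjective}
h^c\colon H^m(\cM)\longrightarrow H^{m+2c}(\cM)
\end{equation}
is onto. If $m\geq4$, then $m+c\geq s$ and this follows from hard Lefschetz. Assume from now on that $m\leq3$.

\begin{claim}\label{cl:char}
We have $m=3$, and the characteristic variety of $\cM$ consists of covectors of rank at most one.
\end{claim}

Filter the complex using only the Hodge filtration of $\cH$: let $G^b$ be the subcomplex with terms $\Omega^j_S\otimes F^{b-j}\cH\otimes\cM$. Since $F^{k+1}\cM_k=0$ and $k\leq2a$, the class $\gamma_{\cM}$ comes from $G^{-a}$. The quotient $G^b/G^{b+1}$ is the tensor product of $\cM$ with the Higgs complex
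\[
\cdots\longrightarrow\Omega^j_S\otimes\operatorname{gr}_F^{-t}\cH\longrightarrow\Omega^{j+1}_S\otimes\operatorname{gr}_F^{-t-1}\cH\longrightarrow\cdots,\qquad t=j-b.
\]
On each fibre, these complexes compute the cohomology of the abelian Lie algebra $\operatorname{Hom}(\mathcal P,\mathcal Q)$ with values in $\Sym^w(\mathcal Q\oplus\mathcal P)$. By Kostant's theorem \cite{Kos}, the cohomology in degree $j$ has one irreducible constituent for each $(3,q)$-shuffle of length $j$. The constituent has $t=w$ if the shuffle leaves the first index in the first block, and $t=0$ otherwise. The second case requires $j\geq3$, and occurs for exactly one shuffle with $j=3$.

For $j\leq3$ and $b\geq-a$ we have $t\leq a+3<w$. So the only cohomology in this range occurs for $j=b=3$, and it is an irreducible homogeneous subbundle $\mathcal K\subset\Omega^3_S\otimes\Sym^w\mathcal P$. If $q_1,q_2,q_3$ is a basis of a fibre of $\mathcal Q^\vee$, then the vectors
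\begin{equation}\label{eq:K}
(p\otimes q_1)\wedge(p\otimes q_2)\wedge(p\otimes q_3)\otimes p^w,\qquad p\in\mathcal P,
\end{equation}
are killed by the Higgs field, so they span the fibre of $\mathcal K$.

It follows that $G^{-a}/G^3$ has no cohomology in degrees at most $3$, so $\gamma_{\cM}$ comes from $G^3$. This complex begins in degree $3$. Hence $m=3$, and $\gamma_{\cM}$ is represented by a nonzero closed form $\phi\in H^0(S,\mathcal K\otimes\cM)$.

Let $\cM'$ be the image of $\phi\colon\mathcal K^\vee\to\cM$. As $\cM$ is simple, the sheaves $\mathcal D_{S,\leq j}\cM'$ form a good filtration of $\cM$. Let $(x,\xi)$ be a point of the characteristic variety. There is a nonzero module map from $\operatorname{gr}\cM$ to the residue field at $(x,\xi)$. It is nonzero on $\cM'$, so it sends $\phi$ to a nonzero vector $\kappa\in\mathcal K_x$. The symbol of the equation $\nabla\phi=0$ gives $\xi\wedge\kappa=0$.

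Write $\xi=\sum p_i\otimes q_i$ and identify $\bigwedge^\bullet(\mathcal P\otimes\mathcal Q^\vee)$ with $(\bigwedge^\bullet\mathcal P)^{\otimes3}$. By \eqref{eq:K}, $\kappa$ is a symmetric tensor in $\mathcal P^{\otimes(3+w)}$. The equation $\xi\wedge\kappa=0$ says that, for each $i$, wedging the $i$-th factor of $\kappa$ with $p_i$ gives zero. If $p_i\neq0$, symmetry forces $\kappa\in\C p_i^{\otimes(3+w)}$. So the nonzero $p_i$ are proportional, which proves the claim.

By hard Lefschetz, $h^{c-1}\colon H^5(\cM)\to H^{3+2c}(\cM)$ is an isomorphism. To prove that \eqref{eq:surjective} is onto, it remains to show that $h\colon H^3(\cM)\to H^5(\cM)$ is onto. Let $\Sigma$ be the support of $\cM$. Then $H^j(\cM)=IH^{j-\codim\Sigma}(\Sigma,\LL)$ for an irreducible local system $\LL$ on a dense open subset of $\Sigma$.

Suppose that $\Sigma=S$. By Claim \ref{cl:char} and Lemma \ref{lem:rankone}, the singular locus of $\cM$ has codimension at least $3$. So $\LL$ extends to $S$, and Lemma \ref{lem:VZ} applies.

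Suppose that $\Sigma\neq S$. The group $IH^{3-\codim\Sigma}(\Sigma,\LL\otimes\cH)$ contains $\gamma_{\cM}\neq0$. By Lemma \ref{lem:rankone}, $\codim\Sigma=3$ and the normalization $S'$ of $\Sigma$ is as in Lemma \ref{lem:VZ}, with $q'=q-1$. Now $\gamma_{\cM}$ is a flat section that embeds $\LL^\vee$ in $\cH$, so $\LL$ extends to $S'$. The map in question is $H^0(S',\LL)\to H^2(S',\LL)$, and Lemma \ref{lem:VZ} applies again.
\end{proof}

Choose a finite morphism $S\to\PP^s$ with hyperplane class $h$. Let $B$ be the Grassmannian of $4$-planes in $\PP^s$, and let $\operatorname{Fl}\subset\PP^s\times B$ be the incidence variety. Put
\[
\mathcal T=S\times_{\PP^s}\operatorname{Fl}\qquad\text{and}\qquad\cX=Y\times_S\mathcal T\subset Y\times B.
\]
These are smooth, and all fibres of $\mathcal T\to B$ have dimension $4$.

\begin{corollary}\label{cor:vertical}
If $w\geq i+8$, there is an $i$-vertical class on $\cX\to B$ whose Gysin image in $H^*(Y\times B)$ is $\mu\times[b]$.
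\end{corollary}

\begin{proof}
Let $\mathcal U$ be the tautological bundle of rank $5$ on $B$. Then $[b]=c_5(\mathcal U^\vee)^c$. On $\operatorname{Fl}$ we therefore have $[b]=h^c\kappa$, where $\kappa=c_4((\mathcal U/\cO(-1))^\vee)^c$. We show that $\mu\kappa$ has the required properties.

The Gysin image of $\kappa$ in $H^*(\PP^s\times B)$ is $\sum_jh^j\times\pr_{B*}(h^{s-j}\kappa)$. This is congruent to $[b]$ modulo $h^5$. Since $\mu h^5\in H^{2s+2}(S,\HH^\vee)=0$, the Gysin image of $\mu\kappa$ is $\mu\times[b]$.

Let $T\to B$ be projective, let $j\geq\dim T-i$, and let $\xi\in\Hg_{g-w+j}(\cX_T)$. Resolving the components of $\mathcal T_T$, we may assume that $\xi$ comes from a Hodge class on $Y\times_ST'$, where $T'\to\mathcal T_T$ is a morphism from a smooth projective variety with $\dim T'\leq\dim T+4$. The push-forward of $\mu\cap\xi$ to $T'$ is $\gamma\cup\mu$, where $\gamma\in H^{2a}(T',\HH)$ is a component of $\xi$ and $a=\dim T'-j\leq i+4\leq w-4$. By Theorem \ref{thm:hodge}, $\gamma\cup\mu=h^c\gamma'$ for some class $\gamma'$. As $\mu$ is algebraic, we may choose $\gamma'$ to be a Hodge class. Then $\kappa\cup\gamma\cup\mu=[b]\cup\gamma'$, and we conclude by pushing forward to $T$.
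\end{proof}

\section{Proof of the main results}

We first turn the relations of Proposition \ref{prop:hecke} into algebraic equivalences.

\begin{proposition}\label{prop:block}
For every $i\geq0$ there are a projective morphism $\cG\to B$ to a smooth complex projective variety, an $i$-vertical class $\eta$ on $\cG$, and disjoint closed subsets $\cG'$ and $\Pi\times B$ of $\cG$, with $\Pi$ smooth projective, such that the following hold. Here $G$ denotes the geometric generic fibre of $\cG\setminus\cG'$.
\begin{enumerate}
\item $\eta|_{\cG'}=0$, and $\eta|_{\Pi\times B}=\alpha\times[b]$ for an algebraic class $\alpha$ on $\Pi$.
\item There is a cycle $y$ on $\Pi$ with $\lambda_\eta(y)\neq0$, and for every prime $\ell$ there is an integer $C$, such that $\ell^{3r+C}y\in\ell^{5r}A(G)_{(\ell)}$ for all $r\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $w=i+8$. The algebraic class $\mu$ is a rational polynomial in Chern classes of globally generated vector bundles. So there is a closed embedding of $Y$ in a product $\Pi$ of Grassmannians such that $\mu=\alpha|_Y$ for some $\alpha\in H^*(\Pi)$. Let $\cG$ be the blow-up of
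\[
\bigl((Y\times\PP^1)\cup(\Pi\times\{\infty\})\bigr)\times B\ \subset\ \Pi\times\PP^1\times B
\]
along $\cX\times\{0\}$. It is the union of $\Pi\times B$ and a smooth variety $\widetilde{\mathcal Y}$, which meet along $Y\times B$. Let $\cG'$ be the strict transform of $Y\times\{0\}\times B$.

The strict transform of $\cX\times\PP^1$ in $\widetilde{\mathcal Y}$ is isomorphic to $\cX\times\PP^1$ and is disjoint from $\cG'$. Pull back the class of Corollary \ref{cor:vertical} to it, and take the Gysin image in $\widetilde{\mathcal Y}$. By Lemma \ref{lem:permanence} the result is $i$-vertical. It vanishes on $\cG'$ and restricts to $\mu\times[b]$ over $\infty$. By the Mayer--Vietoris sequence it can be glued with $\alpha\times[b]$ to a class $\eta$ on $\cG$. This class is $i$-vertical, because it is so on both components. This proves (1).

Let $X\subset Y$ be the geometric generic fibre of $\cX$. The geometric generic fibre of $\widetilde{\mathcal Y}\setminus\cG'$ is the deformation of $Y$ to the normal bundle of $X$. Hence a cycle $z$ on $Y\times\{\infty\}$ is equivalent in $G$ to the pull-back of $z|_X$ to this normal bundle \cite[\S5.2 and \S6.2]{Ful}.

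Apply this to the push-forward of $h\cdot y(\beta,v)$, in the notation of \S\ref{sb:abelian}. By Bertini's theorem, the preimage in $S_v$ of the generic $4$-plane is a smooth connected curve. On this curve $h$ is algebraically equivalent to $d_v$ times a point. So $h\cdot y(\beta,v)$ is divisible by $d_v$ in $A(G)$.

On the other hand $A(\Pi)$ injects into $H_*(\Pi,\Q)$. Hence the class in $A(G)$ of a cycle on $Y\times\{\infty\}$ depends only on its rational cohomology class. Proposition \ref{prop:hecke} now gives the divisibility in (2) for $y=h\cdot y(1,v_0)$. Finally $\lambda_\eta(y)=c_0\int_Y\mu\,h\,\zeta_{v_0}\neq0$ by Lemma \ref{lem:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We enlarge the ground field a finite number of times by adjoining independent parameters and taking the algebraic closure. This does not change the groups $A(-)$.

\emph{Step 1: divisible torsion on a quasi-projective scheme.}
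Let $Z$, $I$ and $\Lambda$ be as in Proposition \ref{prop:quintic}. Apply Proposition \ref{prop:block} three times, with $i_1=3$ and $i_{k+1}=i_k+\dim\cG_k$, to obtain $(G_k,\Pi_k,\eta_k,y_k)$ for $k=1,2,3$. Put
\[
G=Z\times G_1\times G_2\times G_3,\qquad D=Z\times\Pi_1\times\Pi_2\times\Pi_3,\qquad U=G\setminus D.
\]
These schemes do not depend on any prime.

Fix a prime $\ell$. Choose $C$ and classes $y_{k,r}\in A(G_k)_{(\ell)}$ with $\ell^{5r}y_{k,r}=\ell^{3r+C}y_k$. Then $\ell^2y_{k,r+1}-y_{k,r}$ is killed by $\ell^{5r+3}$. Consequently the classes
\[
x_r=\ell^{5r+3}\,y_{1,r}\times y_{2,r}\times y_{3,r}
\]
satisfy
\[
\ell x_{r+1}=\ell^{5r+3}\,(\ell^2y_{1,r+1})\times(\ell^2y_{2,r+1})\times(\ell^2y_{3,r+1})=x_r .
\]
The class $x_0=\ell^{3+3C}y_1\times y_2\times y_3$ is supported on $\Pi_1\times\Pi_2\times\Pi_3$. An abelian group and its localization at $\ell$ have the same $\ell$-primary torsion, so we obtain a homomorphism
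\[
\iota_\ell\colon A_1(Z)\otimes\Q_\ell/\Z_\ell\longrightarrow A_e(U),\qquad z\otimes\ell^{-r}\longmapsto z\times x_r,
\]
where $e$ is independent of $\ell$.

\emph{Step 2: a projective scheme.}
Choose a projective closure $\overline U\subset\PP$ in a projective space such that $\overline U\setminus U$ is the intersection of $\overline U$ with a linear subspace $\PP'$. Put $U^+=\overline U\cup\PP'$. The degree splits the map $A_e(\PP')\to A_e(U^+)$, so the restriction $A_e(U^+)\to A_e(U)$ has a section $\sigma$.

Write $U^+$ as the zero set of a tuple $F$ of forms of equal degree, and let $\A^m$ be the vector space of all such tuples. The scheme
\[
\mathcal F=\{(p,t)\in\PP\times\A^m: F(p)=t(p)\}
\]
is an affine bundle over $\PP$, hence smooth. Its fibre over $0\in\A^m$ has support $U^+$.

\emph{Step 3: a homomorphism that detects the torsion.}
Apply Proposition \ref{prop:pencil} $2m$ times. Each time take $i$ at least as large as the sum of $3$ and the dimensions of all the total spaces $\cG_k$ and $\mathcal N_k$ chosen so far. Let $N_k\to\A^1$ be the complement of $x^{-1}(\infty)$ in the $k$-th geometric generic fibre. Put $M=\prod M_k$ and $\nu=\nu_1\times\dots\times\nu_{2m}$. Then $M$ is the fibre of $\prod N_k\to\A^{2m}$ over the origin.

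For $\eta\in I$, the exterior product of $\eta$, of $\eta_1,\eta_2,\eta_3$, and of the $2m$ classes just chosen is $0$-vertical by Lemma \ref{lem:permanence}(2). Each factor vanishes on the closed subset that we have removed from its family. So Lemma \ref{lem:functional} gives a homomorphism
\[
\Psi\colon A\Bigl(G\times\prod N_k\Bigr)\longrightarrow\Q^I .
\]
By Lemma \ref{lem:permanence}(3), there is an integer $c_1>0$ such that $\Psi$ maps $A(D\times M)$ into $\Lambda'=c_1^{-1}\Lambda$.

Let $\mathcal C_1,\dots,\mathcal C_m\subset\A^2$ be conics as in Lemma \ref{lem:conic}, with $2m$ new independent parameters. Let $N\subset\prod N_k$ be the preimage of $\mathcal C_1\times\dots\times\mathcal C_m$. By Proposition \ref{prop:pencil}(3), $\Psi$ vanishes on the cycles on which one of the $2m$ coordinates equals $-1$. We may therefore apply Lemma \ref{lem:conic}, for $k=1,\dots,m$, to the part of $D\times\prod_l N_l$ that lies over
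\[
\mathcal C_1\times\dots\times\mathcal C_{k-1}\times\A^2\times\{0\}.
\]
We find that $\Psi$ maps $A(D\times N)$ into $\Lambda'$. Hence it induces
\[
\overline\Psi\colon A(U\times N)\longrightarrow\Q^I/\Lambda' .
\]

By the product formula of Lemma \ref{lem:permanence}(2), there is $c_\ell\in\Q^\times$ with $\Psi(z\times x_r\times\nu)=c_\ell\,\ell^{-r}\lambda_Z(z)$ for all $z$ and $r$. The image of $\xi\mapsto\overline\Psi(\iota_\ell(\xi)\times\nu)$ is therefore the whole $\ell$-primary part of $(\Lambda\otimes\Q)/\Lambda'$. Since $\Lambda$ is free of countably infinite rank, this group is isomorphic to $(\Q_\ell/\Z_\ell)^{\oplus\N}$.

\emph{Step 4: a smooth projective variety.}
The first coordinates on the conics define a morphism $\pi\colon N\to\A^m$. It maps $M$ to $0$ and is smooth along $M$. Let $\tau$ be one more independent parameter and put
\[
W'=\{(p,x)\in\PP\times N: F(p)=\tau\cdot\pi(x)(p)\}.
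\]
This is the base change of $\mathcal F$ along $\tau\pi$, so it is smooth along the projective subset $U^+\times M$. Let $W''\to W'_{\rm red}$ be a resolution that is an isomorphism over the smooth locus, and let $W$ be a smooth projective compactification of $W''$, possibly disconnected. Then $U^+\times M$ is a closed subset of $W$.

For $\tau=0$ the equations of $W'$ define $U^+\times N$. We compose restriction, proper push-forward, specialization to $\tau=0$, and restriction again:
\[
\varrho\colon A(W)\longrightarrow A(W'')\longrightarrow A(W')\longrightarrow A(U^+\times N)\longrightarrow A(U\times N).
\]
For $\xi\in A_e(U)$, the class $\sigma(\xi)\times\nu$ on $U^+\times M\subset W$ is represented by a cycle that does not depend on $\tau$. Hence $\varrho(\sigma(\xi)\times\nu)=\xi\times\nu$.

The image of $\xi\mapsto\sigma(\iota_\ell(\xi))\times\nu$ is a countable divisible $\ell$-primary subgroup of $A_{e'}(W)$, where $e'=e+\dim\nu$. By Step 3, $\overline\Psi\circ\varrho$ maps it onto $(\Q_\ell/\Z_\ell)^{\oplus\N}$. So it is itself isomorphic to $(\Q_\ell/\Z_\ell)^{\oplus\N}$. Since $W$ and $e'$ are independent of $\ell$, the group $A_{e'}(W)$ contains $(\Q/\Z)^{\oplus\N}$.

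The ground field is algebraically closed of finite transcendence degree over $\C$, so it is isomorphic to $\C$. Regard $W$ as a complex scheme, embed it in a projective space with codimension at least $2$, and let $X$ be the blow-up along $W$. Then $X$ is rational, and $A_{e'}(W)$ is a direct summand of $A_{e'+1}(X)$. A divisible group has no nonzero homomorphism to the finitely generated group $H^*(X,\Z)$. So our subgroup lies in $\Griff^j(X)$, where $j=\dim X-e'-1$.
\end{proof}

\begin{remark}
On torsion classes, the transcendental Abel--Jacobi map takes values in a group of the form $(\Q/\Z)^d$. Its kernel on the subgroup of Theorem \ref{thm:main} therefore still contains $(\Q/\Z)^{\oplus\N}$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $X$ and $j$ be as in Theorem \ref{thm:main}, and put $a=j$ and $b=\dim X-j$. By the projective bundle formula, $\Griff^a(X)$ is a direct summand of $\Griff^{j'}(X\times\PP^{m-a-b})$ for all $a\leq j'\leq m-b$.
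\end{proof}

\end{document}
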